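\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Optimal shielding and zero area singularities]{The Optimal Shielding Theorem and the Zero Area Singularity Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

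\begin{abstract}
We determine exactly how far an asymptotically flat end of nonpositive mass can be continued before the metric becomes incomplete or the scalar curvature becomes negative. The bound depends only on the mass and the capacity of the end, holds in every dimension $n\ge3$, and is attained by the Schwarzschild metric. This gives a sharp form of the shielding theorem of Lesourd, Unger, and Yau with no largeness assumption on the scalar curvature. The main step is a proof of the Riemannian zero area singularity inequality conjectured by Bray. We also obtain the Penrose inequality for complete manifolds with arbitrary ends.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive mass theorem \cite{SY79} can survive incompleteness and negative scalar curvature, provided that they are kept away from the asymptotically flat end. This is the content of the \emph{shielding theorem}.

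\begin{thm}[Lesourd--Unger--Yau \cite{LUY}]\label{LUY}
Let $(M^n,g)$, $3\le n\le7$, have an asymptotically Schwarzschild end of mass $m$, and let $U_1$, $U_2$ be neighborhoods of infinity with $\overline{U_2}\subset U_1$. Suppose that the $D$-neighborhood of $U_1$ has nonnegative scalar curvature and no points of incompleteness. If
\begin{equation}\label{largeness}
R_g>\frac{32}{D}\left(\frac8D+\frac1{\dist_g(U_2,\partial U_1)}\right)\quad\text{on }\overline{U_1}\setminus U_2,
\end{equation}
then $m\ge0$.
\end{thm}

As a consequence, $m\geq 0$ whenever $M$ is complete and $R_g\ge0$, whatever its other ends look like. General asymptotics and rigidity were treated by Lee--Lesourd--Unger \cite{LLU} and Zhu \cite{Zhu1}. The constant in \eqref{largeness} was improved in \cite{LLU} and, for spin manifolds, by Cecchini--Zeidler \cite{CZ}. Shielding is one of the tools in the recent proofs of the positive mass theorem up to dimension $19$ by Bi--Hao--He--Shi--Zhu \cite{BHHSZ} and in all dimensions by Brendle--Wang \cite{BW}. For initial data sets, see Tsang \cite{Tsang}.

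A largeness assumption such as \eqref{largeness} cannot hold for a scalar flat metric, and so it misses the basic example, the Schwarzschild metric of negative mass. Without such an assumption, it is known \cite{CZ,LLU} that an end of negative mass meets incompleteness or negative scalar curvature within \emph{some} finite distance. That distance is not explicit. It depends on the mass and on weighted Sobolev norms or Poincar\'e constants of the end.

In this paper we find its optimal value. Besides the mass, it involves only the capacity, which we normalize so that the exterior of a Euclidean ball of radius $r$ has capacity $r^{n-2}$. See Definitions \ref{def:AF} and \ref{def:cap}.

\begin{thm}[Optimal shielding]\label{main}
Let $(M^n,g)$, $n\ge3$, have an asymptotically flat end of mass $m$. Let $U$ be a neighborhood of infinity of capacity $\cc$, let $D>0$, and assume that
\begin{enumerate}
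\item $g$ has no points of incompleteness in the $D$-neighborhood of $U$, and
\item $R_g\ge0$ in the $D$-neighborhood of $U$.
\end{enumerate}
If $m\le0$ and $(M,g)$ is not Euclidean space, then
\begin{equation}\label{maineq}
D\le\frac1{n-2}\int_0^{\cc}\frac{c^{\frac2{n-2}}}{\left(c+\frac{|m|}2\right)^{\frac{n-1}{n-2}}}\,dc .
\end{equation}
When $U$ is smooth, equality holds if and only if the $D$-neighborhood of $U$ is the entire Schwarzschild manifold of mass $m$ and $U$ is the exterior of a centered sphere.

In particular, \textup{(1)} and \textup{(2)} imply $m\ge0$ as soon as $D\ge\cc^{\frac1{n-2}}$.
\end{thm}

\begin{rk}
(1) The right side of \eqref{maineq} is strictly decreasing in $|m|$. Thus \eqref{maineq} is the best possible lower bound for $m$ in terms of $\cc$ and $D$. A simpler consequence is
\[
m\ge-2\,\cc^{\frac n{n-1}}(nD)^{-\frac{n-2}{n-1}}.
\]

(2) The threshold $\cc^{1/(n-2)}$ does not involve the mass or any derivative of the metric. If $U=\{|x|>r\}$ and $\kappa^{-1}\delta\le g\le\kappa\delta$ on $U$, it is at most $\kappa^{\frac{n+2}{2(n-2)}}r$.
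\end{rk}

Theorem \ref{main} is deduced from a width inequality which holds for masses of either sign. For $0\le a\le b$, set
\[
W_m(a,b)=\frac1{n-2}\int_a^b\frac{c^{\frac2{n-2}}}{\left(c-\frac m2\right)_+^{\frac{n-1}{n-2}}}\,dc\in[0,\infty].
\]
In the Schwarzschild manifold of mass $m$, this is the distance between the centered spheres of capacities $a$ and $b$.

\begin{thm}[Width inequality]\label{width}
Let $(M^n,g)$, $n\ge3$, have an asymptotically flat end of mass $m$. Let $U_1$, $U_2$ be neighborhoods of infinity with $\overline{U_2}\subset U_1$ and $\partial U_1\ne\emptyset$. If $R_g\ge0$ on $U_1$, then
\begin{equation}\label{widtheq}
\dist_g(U_2,\partial U_1)\le W_m\big(\cc(U_1),\cc(U_2)\big).
\end{equation}
When $U_1$ and $U_2$ are smooth, equality holds if and only if they are the exteriors of two centered spheres in the Schwarzschild manifold of mass $m$.
\end{thm}

For complete manifolds, letting the width tend to infinity shows that $m$ is at least twice the capacity of the other ends; compare \cite{Bi}. Our method also bounds the mass from below in terms of area.

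\begin{thm}[Penrose inequality with arbitrary ends]\label{penroseends}
Let $(M^n,g)$, $n\ge3$, be complete, with $R_g\ge0$ and an asymptotically flat end of mass $m$. Let $A_*$ be the infimum of $\mathcal H^{n-1}(\partial U)$ over all smooth neighborhoods of infinity $U$. Then
\[
m\ge\frac12\left(\frac{A_*}{|S^{n-1}|}\right)^{\frac{n-2}{n-1}}.
\]
\end{thm}

The infimum need not be attained, and $M$ need not contain a closed minimal hypersurface. For $M=\R^3\setminus\{0\}$ this was proved, with rigidity, by Zhu \cite{Zhu2}.

Theorems \ref{main} and \ref{width} rest on the following inequality for manifolds with boundary. It assumes nothing about the mean curvature, the topology, or the number of components of the boundary.

\begin{thm}[Zero area singularity inequality]\label{zas}
Let $(M^n,g)$, $n\ge3$, be an exterior manifold with boundary $\Sigma$, mass $m$, capacity $\cc$, and $R_g\ge0$. Let $\phi$ be the harmonic function which vanishes on $\Sigma$ and tends to $1$ at infinity. Then
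\begin{equation}\label{zaseq}
m\ge2\cc-\frac2{(n-2)^2}\left(\frac1{|S^{n-1}|}\int_\Sigma|\nabla\phi|^{\frac{2(n-1)}n}\,d\mathcal H^{n-1}\right)^{\frac n{n-1}}.
\end{equation}
Equality holds if and only if $(M,g)$ is isometric to $(\{|x|\ge r\},\psi^{\frac4{n-2}}\delta)$ for some $r>0$ and some positive Euclidean harmonic function $\psi$ tending to $1$ at infinity.
\end{thm}

The metric $\phi^{\frac4{n-2}}g$ has mass $m-2\cc$ and collapses $\Sigma$ to a \emph{zero area singularity} (ZAS). The last term in \eqref{zaseq}, with its sign, is the \emph{regular mass} of this singularity \cite{BJ,BrayZAS}. The mass $m_{\mathrm{ZAS}}$ of a general collection of ZAS is defined in \cite{BJ} as the supremum of the upper limits of these regular masses along sequences of hypersurfaces converging to the singularities. Since $\cc>0$, Theorem \ref{zas} proves the \emph{Riemannian ZAS inequality} $m\ge m_{\mathrm{ZAS}}$ conjectured by Bray.

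Robbins \cite{Robbins} proved that inequality for a single ZAS in dimension three, using inverse mean curvature flow. Also in dimension three, and for connected $\Sigma$ with $H_2(M,\Sigma)=0$, Miao \cite{Miao} proved the $L^2$ version of \eqref{zaseq} stated in Proposition \ref{L2} below.

Bray and Jauregui \cite{BJ,BrayZAS} showed that the general ZAS inequality would follow from the Riemannian Penrose inequality and their \emph{conformal conjecture}. The conjecture asks for a harmonic conformal factor for which the outermost minimizing enclosure of $\Sigma$ is minimal and has the same area as $\Sigma$. The difficulty is that the enclosure may touch $\Sigma$, and it need not be minimal where it does. Jauregui \cite{JThesis} maximized the enclosing area over the harmonic conformal class and obtained an enclosure which is minimal off a set of measure zero; see also \cite{JInv}. His conformal factor is not known to be regular at $\Sigma$. Kumar \cite{Kumar} treated the conjecture under a boundedness assumption on this factor.

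We follow the reduction of Bray and Jauregui, but we construct the conformal factor differently. It solves a Robin problem whose coefficient measures how close the minimizing enclosures come to $\Sigma$. Wherever they come very close, the boundary condition gives $\Sigma$ negative mean curvature, and this repels them. A fixed point theorem then produces a smooth conformal factor whose outermost enclosure is disjoint from $\Sigma$, at an arbitrarily small cost in area (Proposition \ref{key}).

\begin{rk}
(1) We use the Riemannian Penrose inequality as a black box. For $n\ge8$ it comes from the recent preprint of Bi and Zhu \cite{BZ}.

(2) The conditions $D\ge\cc^{1/(n-2)}$ and \eqref{largeness} are independent of each other. We do not prove a sharp bound which uses both the capacity and a positive lower bound for $R_g$. We also do not prove the conformal conjecture in its exact form, or treat the equality case of Theorem \ref{penroseends}.
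\end{rk}

\textbf{Definitions and conventions.} Manifolds are smooth, connected, and oriented. They are not assumed to be complete. We write
\[
\omega=|S^{n-1}|,\qquad d\sigma=\omega^{-1}d\mathcal H^{n-1},\qquad p=\frac{2(n-1)}n,\qquad q=\frac{2(n-1)}{n-2}.
\]
Note that $1/p+1/q=1$. The norm of $L^r(\Sigma,d\sigma)$ is denoted by $\|\cdot\|_r$.

\begin{defn}\label{def:AF}
An \emph{asymptotically flat end} is an open subset of $M$, identified with $\{|x|>r_0\}\subset\R^n$, on which
\[
|g_{ij}-\delta_{ij}|+|x||\partial g_{ij}|+|x|^2|\partial^2g_{ij}|=O(|x|^{-\tau}),\qquad R_g=O(|x|^{-\tau'})
\]
for some $\tau>\frac{n-2}2$ and $\tau'>n$. Its \emph{mass} is
\[
m=\lim_{r\to\infty}\frac1{2(n-1)}\int_{|x|=r}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{|x|}\,d\sigma.
\]
The \emph{Schwarzschild manifold} $\mathcal S_m$ is the set where $x\ne0$ and $1+\frac m2|x|^{2-n}>0$, with the metric $(1+\frac m2|x|^{2-n})^{\frac4{n-2}}\delta$. In particular, $\mathcal S_0=\R^n\setminus\{0\}$.
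\end{defn}

\begin{defn}\label{def:cap}
A \emph{neighborhood of infinity} is a connected open set $U\subset M$ which contains $\{|x|>r\}$ for some $r$, and for which $\overline U\setminus\{|x|>r\}$ is compact. It is \emph{smooth} if it is the interior of a smooth domain with boundary. Its \emph{capacity} is
\[
\cc(U)=\inf\frac1{(n-2)\omega}\int_U|\nabla\psi|^2,
\]
where $\psi$ runs over the Lipschitz functions which vanish outside $U$ and equal $1$ for large $|x|$. An \emph{exterior manifold} is the closure of a smooth neighborhood of infinity with nonempty boundary.

We write $\N_t(U)$ for the open $t$-neighborhood of $U$. By the Hopf--Rinow argument, $\N_D(U)$ has no points of incompleteness exactly when $\N_t(U)$ is a neighborhood of infinity for each $t<D$.
\end{defn}

Capacity decreases as $U$ grows, and it does so strictly among smooth $U$. The normal $\nu$ to the boundary of an exterior manifold points into the manifold. The mean curvature is $H=\Div_\Sigma\nu$, so that it is positive for the exterior of a Euclidean ball.

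\section{The obstacle problem for conformal area}

Throughout Sections 2--4, $(M,g)$ is an exterior manifold with boundary $\Sigma$, and $\phi$ is the function in Theorem \ref{zas}. We set
\[
P=\frac{|\nabla\phi|}{n-2},\qquad Y=\|P\|_p.
\]
By the Hopf lemma $P>0$ on $\Sigma$, and $\cc=\|P\|_1$. In this notation, \eqref{zaseq} reads $m\ge2\cc-2Y^2$.

\subsection{Harmonic conformal factors}
For $f\in C(\Sigma)$, let $v_f$ be the harmonic function which equals $f$ on $\Sigma$ and tends to $0$ at infinity. The Poisson kernel is bounded on compact sets disjoint from $\Sigma$. By the usual barriers and Schauder estimates on the end, it follows that
\begin{equation}\label{decay}
|v_f|+|x||\nabla v_f|+|x|^2|\nabla^2v_f|\le C\|f\|_1|x|^{2-n}\quad\text{for }|x|\ge r_1,
\end{equation}
where $C$ and $r_1$ depend only on $(M,g)$. Green's identity for $\phi$ and $v_f$ gives
\begin{equation}\label{flux}
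\lim_{r\to\infty}\int_{|x|=r}\partial_rv_f\,d\sigma=-(n-2)\int_\Sigma fP\,d\sigma.
\end{equation}

A \emph{factor} is a function $u=\phi+v_f$ with $f>0$. The constant $1$ is a factor. If $u$ is smooth up to $\Sigma$, then $g_u=u^{\frac4{n-2}}g$ is asymptotically flat, and its scalar curvature has the same sign as $R_g$. Its capacity potential is $\phi/u$. Marking the quantities of $g_u$ with a subscript, we have on $\Sigma$
\begin{equation}\label{conf1}
d\sigma_u=u^q\,d\sigma,\qquad P_u=u^{1-q}P,\qquad H_u=u^{1-q}(Hu+q\,\partial_\nu u).
\end{equation}
Together with \eqref{flux} and the conformal change formula for the mass, this gives
\begin{equation}\label{conf2}
\cc_u=\int_\Sigma uP\,d\sigma,\qquad m_u-2\cc_u=m-2\cc,\qquad Y_u=Y.
\end{equation}

\subsection{Minimizing enclosures}
Attach a collar $M_-=\Sigma\times(-1,0)$ to $M$, and extend $g$ smoothly to $\hat M=M\cup M_-$. Near $\Sigma$ we use Fermi coordinates $(z,s)$, in which $M=\{s\ge0\}$. An \emph{enclosure} is a set $E\subset\hat M$ of finite perimeter such that $M_-\subset E$ and $E\cap M$ is bounded. We ignore null sets, and we write $\partial E$ for the support of the perimeter measure. For a factor $u$, define
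\[
\A_u(E)=\int_{\partial^*E}u^q\,d\sigma,\qquad A(u)=\inf_E\A_u(E).
\]
For background on sets of finite perimeter, see \cite{Giusti,Maggi}.

\begin{lem}\label{exist}
Minimizing enclosures exist, and one of them, $E_u$, contains all the others. It is disjoint from $\{|x|>r_2\}$, where $r_2$ depends only on $(M,g)$ and an upper bound for $u$.
\end{lem}

\begin{proof}
Apply \eqref{decay} to $u-1$. It shows that $u^q\nabla|x|/|\nabla|x||$ has positive divergence on $\{|x|\ge r_2\}$, for some $r_2$ as in the statement. By the divergence theorem, removing $E\cap\{|x|>r_2\}$ from $E$ strictly decreases $\A_u$, unless this set is null. The direct method now gives minimizers. By the submodularity inequality
\[
\A_u(E\cup F)+\A_u(E\cap F)\le\A_u(E)+\A_u(F),
\]
the union of two minimizers is a minimizer. Hence a minimizer of largest volume contains all the others.
\end{proof}

We use the Riemannian Penrose inequality in the following form.

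\begin{thm}[Bray \cite{Bray}, Bray--Lee \cite{BL}, Bi--Zhu \cite{BZ}]\label{RPI}
Let $R_g\ge0$ on $M$ and let $u$ be a smooth factor. Suppose that $E_u$ minimizes $g_u$-perimeter, without constraint, in all sufficiently small balls of $\hat M$. Then
\[
m_u\ge\tfrac12A(u)^{2/q}.
\]
If equality holds, then the region outside $E_u$, with the metric $g_u$, is isometric to the region outside the horizon of $\mathcal S_{m_u}$.
\end{thm}

Indeed, under this hypothesis $\partial E_u$ is an area minimizing boundary across which the metric is smooth, and it is the outermost minimizing enclosure of itself. This is the setting of the main theorem of \cite{BZ}. For $n\le7$ the boundary is smooth, and the inequality is that of \cite{Bray,BL}. The hypothesis holds automatically if $\partial E_u\cap\Sigma=\emptyset$.

\subsection{Contact points}
We need two facts about the points at which a minimizing enclosure touches $\Sigma$. The first says that the enclosure is nearly flat there, with no more than a modulus of continuity for the weight.

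\begin{lem}\label{flat}
Let $\mathcal U$ be a set of factors which is compact in the supremum norm, and let $\eta>0$. There is $\delta_0>0$ such that, if $u\in\mathcal U$, $E$ minimizes $\A_u$, $y\in\Sigma\cap\partial E$, and $\delta<\delta_0$, then
\[
\vol\big(E\cap M\cap B_{2\delta}(y)\big)\le\eta\,\delta^n.
\]
\end{lem}

\begin{proof}
Suppose that this fails for $u_j$, $E_j$, $y_j$, and $\delta_j\to0$. Use Fermi coordinates centered at $y_j$, with normal coordinates on $\Sigma$, and dilate them by $\delta_j^{-1}$. Let $\mathbb H=\{s<0\}$ and let $\Per$ denote Euclidean perimeter. The family $\mathcal U$ is equicontinuous and bounded below by a positive constant. So on any fixed ball $B_R$, a constant multiple of $\A_{u_j}$ agrees with $\Per$ up to a factor $1+o(1)$.

Let $B\subset B_R$ be a ball, and let $F$ differ from $E_j$ in a compact subset of $B$. Then $F\cap\mathbb H$ differs from $\mathbb H$ in a compact subset of $B$, so that $\Per(F\cap\mathbb H;B)\ge\Per(\mathbb H;B)$. Submodularity gives $\Per(F\cup\mathbb H;B)\le\Per(F;B)$. Since $F\cup\mathbb H$ is an admissible competitor, we obtain
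\[
\Per(E_j;B)\le(1+o(1))\Per(F;B),
\]
with $o(1)$ independent of $B$ and $F$.

Take $F=E_j\cup B'$ and $F=E_j\setminus B'$ for small balls $B'$. The isoperimetric inequality then gives the usual two-sided volume density estimates at the origin, uniformly in $j$. By the standard compactness argument, a subsequence converges in $L^1_{\mathrm{loc}}$ to a perimeter minimizer $E_\infty\subset\R^n$ with $\mathbb H\subset E_\infty$ and $0\in\partial E_\infty$.

A tangent cone to $E_\infty$ at infinity is a nontrivial minimizing cone containing $\mathbb H$, and is therefore equal to $\mathbb H$ \cite[Chapter 15]{Giusti}. By the monotonicity formula, $E_\infty$ is itself a cone, so $E_\infty=\mathbb H$. This contradicts the assumed lower bound on the volume of $E_j\setminus\mathbb H$.
\end{proof}

\begin{lem}\label{barrier}
Let $u$ be a smooth factor and let $E$ minimize $\A_u$. Then $Hu+q\,\partial_\nu u\ge0$ on $\Sigma\cap\partial E$.
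\end{lem}

\begin{proof}
Suppose that $Hu+q\,\partial_\nu u<0$ at $y\in\Sigma$, and extend $u$ smoothly across $\Sigma$. Near $y$, set $\zeta=s+\dist_\Sigma(y,z)^4$ and $Z=\nabla\zeta/|\nabla\zeta|$. Then $\Div(u^qZ)<0$ at $y$, and hence in a neighborhood $O$ of $y$. For small $t>0$, the set $G=\{\zeta<t\}\cap M$ has compact closure in $O$. For almost every such $t$, the divergence theorem gives
\[
0\le\A_u(E\cup G)-\A_u(E)\le\omega^{-1}\int_{G\setminus E}\Div(u^qZ).
\]
Thus $G\setminus E$ is null, and $y\notin\partial E$.
\end{proof}

\section{Construction of the conformal factor}

The main result of this section is an approximate form of the conformal conjecture. It involves no curvature assumption.

\begin{prop}\label{key}
Let $u_0$ be either $\phi$ or $1$, and let $\ve\in(0,\frac12)$. There is a smooth positive function $f$ on $\Sigma$ such that the factor $u=u_0+v_f$ satisfies $\partial E_u\cap\Sigma=\emptyset$ and
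\begin{equation}\label{areabound}
(1-\ve)\int_\Sigma f^q\,d\sigma\le A(u)+\ve.
\end{equation}
\end{prop}

We write $u_f=u_0+v_f$. Fix the constants
\[
\theta=\frac\ve3,\qquad\lambda=1-2\theta,\qquad K=1+\max_\Sigma\Big|\partial_\nu u_0+\frac{Hu_0}q\Big|,
\]
and choose $\Lambda$ so large that
\begin{equation}\label{Lambda}
\theta\Lambda\ge\max\Big\{\max_\Sigma|H|,\ K,\ K\sigma(\Sigma)\Big\}.
\end{equation}
Our aim is to solve
\begin{equation}\label{robin}
-\partial_\nu v_f=\Lambda(b-\lambda)f+K\quad\text{on }\Sigma,
\end{equation}
where $b:\Sigma\to[0,1]$ is an averaged indicator function of the contact set. It will be defined at a scale $\delta$, which is chosen last.

\subsection{An a priori bound}
We recall that a harmonic function with bounded weak Neumann data is in $W^{1,r}$ near $\Sigma$ for every $r<\infty$. In particular,
\begin{equation}\label{holder}
\|f\|_{C^{1/2}(\Sigma)}\le C\big(\|\partial_\nu v_f\|_\infty+\|f\|_\infty\big).
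\end{equation}

\begin{lem}\label{apriori}
There is a constant $L$, depending only on $(M,g)$, $K$, and $\Lambda$, with the following property. If a continuous $f>0$ satisfies $|\partial_\nu v_f|\le\Lambda f+K$, and \eqref{areabound} holds for $u=u_f$, then $f\le L$.
\end{lem}

\begin{proof}
By \eqref{decay}, $u_f\le C$ on the coordinate sphere of radius $r=r_1+\|f\|_1^{1/(n-2)}$. Using this sphere as a competitor gives
\[
A(u_f)\le Cr^{n-1}\le C(1+\|f\|_q)^{q/2}.
\]
Then \eqref{areabound} bounds $\|f\|_q$ in terms of $(M,g)$ alone. By \eqref{holder},
\[
\|f\|_{C^{1/2}}\le C\big((\Lambda+1)\|f\|_\infty+K\big).
\]
We conclude with the interpolation inequality $\|f\|_\infty\le\eta\|f\|_{C^{1/2}}+C_\eta\|f\|_q$, taking $\eta$ small.
\end{proof}

\subsection{The spaces for the fixed point argument}
For $F\in C(\Sigma)$, the Lax--Milgram theorem gives a unique decaying harmonic function $v$ with
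\[
-\partial_\nu v+\Lambda\lambda v=F\quad\text{on }\Sigma
\]
in the weak sense. Set $TF=v|_\Sigma$. By the maximum principle, $T$ preserves order, $\|TF\|_\infty\le\|F\|_\infty/(\Lambda\lambda)$, and $T1>0$. Combining this with \eqref{holder}, we find positive constants $L_0$, $L_1$ such that $T$ maps every continuous $F$ with $K\le F\le\Lambda L+K$ into
\[
\mathcal F=\{f\in C(\Sigma):f\ge L_0,\ \|f\|_{C^{1/2}}\le L_1\}.
\]
This is a compact convex subset of $C(\Sigma)$. By the maximum principle, the factors $u_f$ with $f\in\mathcal F$ form a compact set in the supremum norm, and they lie between two positive constants. Let $r_2$ be the radius which Lemma \ref{exist} provides for all of them.

Let $\mathcal W$ be the set of functions $w:\hat M\to[0,1]$ of bounded variation such that
\[
w=1\text{ on }M_-,\qquad w=0\text{ on }\{|x|>r_2\},\qquad|Dw|(\hat M)\le L_2.
\]
Here $L_2$ is chosen so large that $\mathcal W$ contains the characteristic function of $E_{u_f}$ for every $f\in\mathcal F$. The set $\mathcal W$ is convex, and it is compact in $L^1$. By the coarea formula,
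\begin{equation}\label{coarea}
\A_u(w):=\omega^{-1}\int u^q\,d|Dw|=\int_0^1\A_u(\{w>t\})\,dt\ge A(u).
\end{equation}
For $f\in\mathcal F$, define
\[
\mathcal M(f)=\{w\in\mathcal W:\A_{u_f}(w)=A(u_f)\}.
\]
This set is nonempty, and it is convex because $\A_{u_f}$ is convex. The graph of $\mathcal M$ is closed, because $(f,w)\mapsto\A_{u_f}(w)$ is lower semicontinuous and $f\mapsto A(u_f)$ is continuous. If $w\in\mathcal M(f)$, then almost every superlevel set of $w$ is a minimizing enclosure, by \eqref{coarea}. Hence
\begin{equation}\label{below}
w\le\chi_{E_{u_f}}\quad\text{for all }w\in\mathcal M(f).
\end{equation}

\subsection{The contact function}
Fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and is supported in $[0,1)$. For small $\delta>0$ and $y,z\in\Sigma$, let $k_\delta(y,z)$ be the function $\chi(\dist_\Sigma(y,z)/\delta)$, normalized so that $\int_\Sigma k_\delta(y,z)\,d\sigma(z)=1$. Then $k_\delta$ is smooth, $k_\delta\le C\delta^{1-n}$, and $\int_\Sigma k_\delta(y,z)\,d\sigma(y)\to1$ uniformly as $\delta\to0$. For $w\in\mathcal W$, define
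\[
\beta_w(z)=\frac1\delta\int_0^\delta\big(1-w(z,s)\big)\,ds,\qquad b_w(y)=\int_\Sigma k_\delta(y,z)\beta_w(z)\,d\sigma(z).
\]
The function $b_w$ is smooth and takes values in $[0,1]$. The map $w\mapsto b_w$ is continuous from $L^1$ to $C(\Sigma)$.

\begin{lem}\label{contact}
If $\delta$ is sufficiently small, then the following hold for all $f\in\mathcal F$ and $w\in\mathcal M(f)$:
\begin{enumerate}
\item $\int_\Sigma b_wf^q\,d\sigma\le A(u_f)+\theta$, and
\item $b_w\ge1-\theta$ on $\Sigma\cap\partial E_{u_f}$.
\end{enumerate}
\end{lem}

\begin{proof}
Neither $\mathcal F$ nor $\mathcal W$ depends on $\delta$. Below, $o(1)$ denotes quantities which tend to $0$ with $\delta$, uniformly on $\mathcal F\times\mathcal W$.

Since $\mathcal F$ is equicontinuous,
\[
\int_\Sigma b_wf^q\,d\sigma=\int_\Sigma\beta_wf^q\,d\sigma+o(1).
\]
We have $w=1$ for $s<0$. So for almost every $z$, the number $\beta_w(z)$ is at most the variation of $w(z,\cdot)$ on $[0,\delta]$, including any jump at $s=0$. Integrating in $z$ gives
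\[
\int_\Sigma\beta_wf^q\,d\sigma\le(1+o(1))\,\omega^{-1}\int_{\Sigma\times[0,\delta]}f(z)^q\,d|Dw|.
\]
For $0\le s\le\delta$ we have $f(z)\le u_f(z,0)\le u_f(z,s)+o(1)$. As $|Dw|(\hat M)\le L_2$, the right side is at most $\A_{u_f}(w)+o(1)$. This proves (1).

By \eqref{below} and the bound on $k_\delta$,
\[
1-b_w(y)\le C\delta^{-n}\vol\big(E_{u_f}\cap M\cap B_{2\delta}(y)\big).
\]
So (2) follows from Lemma \ref{flat}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Fix $\delta$ as in Lemma \ref{contact}, and consider the set-valued map
\[
(f,w)\longmapsto\Big\{T\big(\Lambda b_w\min(f,L)+K\big)\Big\}\times\mathcal M(f).
\]
It sends the compact convex set $\mathcal F\times\mathcal W\subset C(\Sigma)\times L^1$ to itself. Its graph is closed, and its values are nonempty and convex. By the Kakutani--Fan--Glicksberg theorem \cite{Glicksberg}, it has a fixed point $(f,w)$. Write $v=v_f$, $u=u_f$, and $b=b_w$. Then $w\in\mathcal M(f)$ and
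\begin{equation}\label{truncated}
-\partial_\nu v=\Lambda b\min(f,L)-\Lambda\lambda f+K\le\Lambda(b-\lambda)f+K.
\end{equation}

We first prove \eqref{areabound}. Testing the equation for $v$ with $v^{q-1}$ gives
\[
0\le\frac{q-1}\omega\int_Mv^{q-2}|\nabla v|^2\le\Lambda\int_\Sigma(b-\lambda)f^q\,d\sigma+K\int_\Sigma f^{q-1}\,d\sigma.
\]
Now use $f^{q-1}\le1+f^q$, the choice \eqref{Lambda}, and Lemma \ref{contact}(1). We obtain
\[
\lambda\int_\Sigma f^q\,d\sigma\le A(u)+2\theta+\theta\int_\Sigma f^q\,d\sigma.
\]
Since $\lambda-\theta=1-\ve$, this implies \eqref{areabound}.

Next, the equality in \eqref{truncated} shows that $|\partial_\nu v|\le\Lambda f+K$. By Lemma \ref{apriori}, $f\le L$. Thus the truncation has no effect, and $v$ solves \eqref{robin}. This is a linear Robin condition with smooth coefficients, so $v$ is smooth up to $\Sigma$.

Finally, suppose that $y\in\Sigma\cap\partial E_u$. Lemma \ref{contact}(2) gives $b(y)-\lambda\ge\theta$. By \eqref{robin} and the choice of $K$ and $\Lambda$, at $y$ we have
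\[
\partial_\nu u+\frac{Hu}q=\Big(\partial_\nu u_0+\frac{Hu_0}q-K\Big)+\Big(\frac Hq-\Lambda(b-\lambda)\Big)f\le-1.
\]
This contradicts Lemma \ref{barrier}. Hence $\partial E_u\cap\Sigma=\emptyset$.
\end{proof}

\section{Proof of Theorem \ref{zas}}

In this section we assume that $R_g\ge0$.

\subsection{The inequality}
Set $m_0=m-2\cc$ if $u_0=\phi$, and $m_0=m$ if $u_0=1$. Apply Proposition \ref{key} with $\ve=\ve_j\to0$. We obtain functions $f_j$ and factors $u_j=u_0+v_{f_j}$. Let $X_j=A(u_j)^{1/q}$.

Theorem \ref{RPI} applies to each $u_j$. Together with \eqref{conf2} and H\"older's inequality, it gives
\begin{equation}\label{chain}
\tfrac12X_j^2\le m_{u_j}=m_0+2\int_\Sigma f_jP\,d\sigma\le m_0+2Y\|f_j\|_q.
\end{equation}
By \eqref{areabound}, $\|f_j\|_q\le(1+o(1))X_j+o(1)$. It follows that $X_j$ is bounded, and therefore $\|f_j\|_q\le X_j+o(1)$. Completing the square in \eqref{chain}, we find
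\begin{equation}\label{square}
\limsup_{j\to\infty}\tfrac12(X_j-2Y)^2\le m_0+2Y^2.
\end{equation}
With $u_0=\phi$, this gives $m-2\cc+2Y^2\ge0$, which is \eqref{zaseq}.

With $u_0=1$, we have $u_j\ge1$ and hence $X_j\ge A(1)^{1/q}$. For later use, we record the resulting bound
\begin{equation}\label{shieldedpenrose}
A(1)^{1/q}\le2Y+\sqrt{2m+4Y^2}.
\end{equation}

\subsection{The equality case}
The exterior of a Euclidean ball of radius $r$ has $m=0$ and $\cc=Y^2=r^{n-2}$. By \eqref{conf2}, equality therefore holds for all the metrics listed in Theorem \ref{zas}.

Conversely, suppose that $m-2\cc=-2Y^2$, and take $u_0=\phi$ above. By \eqref{square}, $X_j\to2Y$. A subsequence of $f_j$ converges weakly in $L^q$ to some $f$ with $\|f\|_q\le2Y$. By \eqref{chain}, $\int_\Sigma fP\,d\sigma\ge2Y^2$. So equality holds in H\"older's inequality, and
\[
f=2Y^{2-p}P^{p-1}.
\]
In particular, $u=\phi+v_f$ is a smooth factor. The Poisson representation shows that $u_j\to u$ locally uniformly in $M\setminus\Sigma$.

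If $E$ is an enclosure with $\partial E\cap\Sigma=\emptyset$, then
\[
\A_u(E)=\lim_j\A_{u_j}(E)\ge\lim_jX_j^q=(2Y)^q=\A_u(M_-).
\]
Any enclosure can be pushed off $\Sigma$ by a flow, with an arbitrarily small change in $\A_u$. Thus $M_-$ is a minimizing enclosure, and Lemma \ref{barrier} gives $H_u\ge0$. From \eqref{conf2} we also get
\begin{equation}\label{values}
m_u=\cc_u=2Y^2=\tfrac12A(u)^{2/q}.
\end{equation}

We claim that $H_u=0$. In this paragraph we work in the metric $g_u$ and drop the subscript. For small $t\ge0$, the set $\{\phi\ge t\}$ is an exterior manifold with capacity potential $(\phi-t)/(1-t)$. Let $I(t)=\int_{\{\phi=t\}}P^p\,d\sigma$. Applying \eqref{zaseq} to this manifold gives
\[
\Phi(t):=m-\frac{2\cc}{1-t}+\frac{2I(t)^{2/p}}{(1-t)^2}\ge0.
\]
By \eqref{values}, $\Phi(0)=0$ and $\Phi'(0)=\frac4pY^{2-p}I'(0)$. Hence $I'(0)\ge0$. On the other hand, harmonicity of $\phi$ gives $\partial_\nu P=-HP$, so that
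\[
I'(0)=-\frac{p-1}{n-2}\int_\Sigma HP^{p-1}\,d\sigma.
\]
Since $H\ge0$, the claim follows.

Now $\Sigma$ is a smooth minimal hypersurface for $g_u$, so $M_-$ minimizes $g_u$-perimeter in small balls. By the submodularity argument in the proof of Lemma \ref{flat}, the same is true of $E_u$. Theorem \ref{RPI} and \eqref{values} show that the region outside $E_u$ is the exterior of a Schwarzschild horizon. This region has capacity $m_u$, which equals $\cc_u$. Its capacity potential, extended by zero, therefore minimizes the Dirichlet energy on $M$, and so it equals $\phi/u$. As $\phi/u>0$ off $\Sigma$, we conclude that $E_u=M_-$.

Thus $(M,g_u)$ is the exterior of a Schwarzschild horizon. The function $1/u$ is $g_u$-harmonic, so $g=u^{-\frac4{n-2}}g_u$ has the stated form. \qed

\section{Proofs of the main theorems}

\subsection{The width inequality}
The form of Theorem \ref{zas} that we need is the following. For $n=3$, under the topological assumptions mentioned in the introduction, it is due to Miao \cite{Miao}.

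\begin{prop}\label{L2}
On an exterior manifold with $R_g\ge0$,
\begin{equation}\label{L2eq}
\int_\Sigma P^2\,d\sigma\ge\Big(\cc-\frac m2\Big)_+^{\frac{n-1}{n-2}}\,\cc^{-\frac2{n-2}}.
\end{equation}
Equality holds only for the exterior of a centered sphere in $\mathcal S_m$.
\end{prop}

\begin{proof}
By Theorem \ref{zas} and H\"older's inequality,
\begin{equation}\label{interp}
\Big(\cc-\frac m2\Big)_+^{\frac{n-1}n}\le Y^p\le\cc^{\frac2n}\Big(\int_\Sigma P^2\,d\sigma\Big)^{\frac{n-2}n}.
\end{equation}
If equality holds in \eqref{L2eq}, then $P$ is constant on $\Sigma$, and $g=\psi^{\frac4{n-2}}\delta$ on $\{|x|\ge r\}$ as in Theorem \ref{zas}. By \eqref{conf1}, $P=\psi^{1-q}/r$ on $\Sigma$. So $\psi$ is constant on $\Sigma$, and hence $\psi=1+\frac m2|x|^{2-n}$.
\end{proof}

We also recall Hadamard's variational formula. Suppose that the boundaries of smooth neighborhoods of infinity $V_t$ move smoothly with velocity $\xi\nu$, where $\xi>0$. For $t'>t$, apply \eqref{flux} to $\phi_t-\phi_{t'}$ on $V_{t'}$. This gives
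\[
\cc(V_{t'})-\cc(V_t)=\int_{\partial V_{t'}}\phi_tP_{t'}\,d\sigma,
\]
and therefore
\begin{equation}\label{hadamard}
\frac d{dt}\cc(V_t)=(n-2)\int_{\partial V_t}\xi P_t^2\,d\sigma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{width}]
Write $\cc_i=\cc(U_i)$ and $D=\dist(U_2,\partial U_1)$. Given a small $\ve>0$, we mollify the function $\min\{\dist(\cdot,M\setminus U_1),D\}$. We obtain a smooth function $\rho$ within $\ve$ of it, with $|\nabla\rho|\le1+\ve$.

For $t\in(\ve,D-\ve)$, let $V_t$ be the component of $\{\rho>t\}$ containing $U_2$, and let $c(t)=\cc(V_t)$. The function $c$ is nondecreasing, with values in $[\cc_1,\cc_2]$. The regular values of $\rho$ in this interval form an open set of full measure. At such a value, $\overline{V_t}\subset U_1$ is an exterior manifold, and its boundary moves with speed $1/|\nabla\rho|$. By \eqref{hadamard},
\begin{equation}\label{ode}
c'(t)\ge\frac{n-2}{1+\ve}\int_{\partial V_t}P_t^2\,d\sigma>0.
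\end{equation}
In particular, $\cc_1<\cc_2$.

If $m>0$ and $\cc_1\le m/2$, then $W_m(\cc_1,\cc_2)=\infty$ and there is nothing to prove. Otherwise, $t\mapsto W_m(\cc_1,c(t))$ is finite and nondecreasing. By \eqref{ode} and Proposition \ref{L2}, its derivative is at least $(1+\ve)^{-1}$ almost everywhere. Hence
\[
W_m(\cc_1,\cc_2)\ge\frac{D-2\ve}{1+\ve}.
\]
Letting $\ve\to0$ proves \eqref{widtheq}.

In $\mathcal S_m$, the region $\{|x|>r\}$ has capacity $c=r^{n-2}+m/2$. The radial line element is
\[
\Big(1+\frac m2r^{2-n}\Big)^{\frac2{n-2}}dr=\frac1{n-2}\,c^{\frac2{n-2}}\Big(c-\frac m2\Big)^{-\frac{n-1}{n-2}}dc.
\]
So equality holds for centered spheres.

Conversely, suppose that equality holds and that $U_1$, $U_2$ are smooth. Now let
\[
V_t=\{x\in U_1:\dist(x,\partial U_1)>t\},\qquad c(t)=\cc(V_t).
\]
For small $t$, this is a smooth neighborhood of infinity, and \eqref{widtheq} gives
\[
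t\le W_m(\cc_1,c(t)),\qquad D-t\le W_m(c(t),\cc_2).
\]
The sum of these two inequalities is an equality, so each of them is an equality. Differentiating the first at $t=0$ and using \eqref{hadamard}, we get equality in \eqref{L2eq} for $\overline{U_1}$. Thus $U_1$ is the exterior of a centered sphere in $\mathcal S_m$. Then $V_D$ is also the exterior of a centered sphere. It contains $U_2$ and has capacity $\cc_2$, so it equals $U_2$.
\end{proof}

\subsection{The shielding theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $m\le0$ and that $(M,g)$ is not Euclidean space. Write $\N_t=\N_t(U)$ and $F(c)=W_m(0,c)$, so that \eqref{maineq} reads $D\le F(\cc)$.

Let $0<t<D$. If $\partial\N_t$ were empty, then $M=\N_t$ would be complete, with one end and $R_g\ge0$. This is excluded by the usual positive mass theorem and its rigidity statement \cite{SY79,Lee,BW}. Hence Theorem \ref{width} applies to $U\subset\N_t$, and it gives
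\begin{equation}\label{first}
t\le F(\cc)-F(\cc(\N_t))\le F(\cc).
\end{equation}
Letting $t\to D$ proves \eqref{maineq}. We have $W_0(0,\cc)=\cc^{1/(n-2)}$, and $W_m(0,\cc)$ is strictly smaller when $m<0$. This proves the last assertion of the theorem.

In $\mathcal S_m$, the number $F(\cc)$ is the distance from the centered sphere of capacity $\cc$ to the singularity. So equality holds in the case described in the theorem.

Conversely, suppose that $U$ is smooth and $D=F(\cc)$. Applying \eqref{maineq} to $\N_t$ gives $D-t\le F(\cc(\N_t))$. It follows that the first inequality in \eqref{first} is an equality for every $t<D$. By Theorem \ref{width}, whenever $\N_t$ is smooth, $U$ and $\N_t$ are the exteriors of centered spheres in $\mathcal S_m$.

Let $t_*\in(0,D]$ be maximal such that $\N_t$ is smooth for all $t<t_*$. After rotations, the isometries just obtained agree on $U$. They therefore fit together into an isometry $\iota$ from the $t_*$-neighborhood of $U$ in $\mathcal S_m$ onto $\N_{t_*}$. If $t_*=D$, we are done.

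Suppose that $t_*<D$. The domain of $\iota$ is then bounded by a centered sphere $S$, which has positive mean curvature because $m\le0$. By hypothesis (1), the normal exponential map of $\partial U$ extends $\iota$ smoothly up to $S$. By continuity the extension is an isometric immersion, and it maps $S$ into $\partial\N_{t_*}$.

We claim that the extension is injective. If two points of $S$ had the same image, then their one-sided neighborhoods would have images with disjoint interiors. In normal coordinates at the common point, these images would be $\{x^n\ge h_1\}$ and $\{x^n\le h_2\}$, with $h_2\le h_1$ and with $h_i$ and $\nabla h_i$ vanishing at the origin. Positivity of the mean curvature gives $\Delta h_1(0)<0<\Delta h_2(0)$, which is impossible.

Hence $\N_{t_*}$ is smooth, and so is $\N_t$ for $t$ slightly larger than $t_*$. This contradicts the choice of $t_*$.
\end{proof}

\subsection{The Penrose inequality with arbitrary ends}

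\begin{proof}[Proof of Theorem \ref{penroseends}]
If $M$ is itself a neighborhood of infinity, then $A_*=0$, and the claim is the positive mass theorem. Otherwise, fix a neighborhood of infinity $U$, of capacity $\cc$. For every $D$, the set $\N_D(U)$ is a neighborhood of infinity with nonempty boundary.

Construct $V_t$ and $c(t)$ as in the proof of \eqref{widtheq}, with $U_2=U$, $U_1=\N_D(U)$, $\ve=1$, and $D>2$. Since $c$ is nondecreasing and $0\le c\le\cc$, there is a regular value $t$ with $c'(t)\le\cc/(D-2)$. By \eqref{ode} and the second inequality in \eqref{interp}, the exterior manifold $\overline{V_t}$ satisfies
\[
Y^p\le\cc\left(\frac2{(n-2)(D-2)}\right)^{\frac{n-2}n}.
\]

Every enclosure of $\partial V_t$ can be pushed off $\partial V_t$ and then approximated in perimeter by smooth enclosures. The unbounded component of the region outside a smooth enclosure is a smooth neighborhood of infinity in $M$. Hence $A(1)\ge A_*/\omega$ on $\overline{V_t}$, and \eqref{shieldedpenrose} gives
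\[
(A_*/\omega)^{1/q}\le2Y+\sqrt{2m+4Y^2}.
\]
As $D\to\infty$ we have $Y\to0$. We conclude that $m\ge\frac12(A_*/\omega)^{2/q}$.
\end{proof}

\end{document}
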